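\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\HH{{\mathbb H}}
\def\GG{{\mathbb G}}
\def\bg{{\mathbf g}}
\def\eps{\varepsilon}

\begin{document}

\title[Subelliptic eikonal equations and the Sard conjecture]{Sharp partial regularity for subelliptic eikonal equations and a counterexample to the minimizing Sard conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the eikonal equation of a system of H\"ormander vector fields, with zero data on the boundary of a smooth bounded domain of $\R^n$. We show that the solution is smooth outside a closed set of Hausdorff dimension at most $n-1$, which is optimal. For a point target, even almost everywhere differentiability may fail: we construct a $C^\infty$ sub-Riemannian structure of constant rank whose singular minimizers from one point reach a set of positive measure. This disproves the minimizing Sard conjecture.
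\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded open set with smooth boundary $\Gamma$, and let $X_1,\dots,X_N$ be smooth vector fields on a neighbourhood of $\overline\Omega$. Here \emph{smooth} may be read as $C^\infty$ or as real analytic. We assume H\"ormander's condition: the fields and their iterated brackets span $\R^n$ at each point. We denote by $T$ the continuous viscosity solution of
\[
\sum_{j=1}^N(X_jT)^2=1\ \text{ in }\Omega,\qquad T=0\ \text{ on }\Gamma,
\]
that is, the sub-Riemannian distance to $\Gamma$.

\begin{definition}
We write $\sing\supp T$ for the set of points of $\Omega$ in no neighbourhood of which $T$ is smooth, and $\sing_LT$ for the set of points $x\in\Omega$ with $\limsup_{x'\to x}|T(x')-T(x)|/|x'-x|=\infty$.
\end{definition}

Albano, Cannarsa and Scarinci \cite{ACS2} proved that $\sing\supp T$ has Lebesgue measure zero. For the subset $\sing_LT$, the dimension bound $n-\frac12$ follows from the exterior sphere condition for the hypograph of $T$ \cite{N} and a theorem of Marigonda, Nguyen and Vittone \cite{MNV}, which is sharp under that condition alone. Estimates of dimension $n-1$ were obtained for other classes of control systems in \cite{CNN,CMN}, and for the cut locus in regions of semiconcavity in \cite{MM,FR}. We prove the following, with no further assumption.

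\begin{theorem}\label{t:lip}
$\sing_LT$ is covered by countably many Lipschitz images of subsets of $\R^{n-1}$, and $\mathcal H^{n-1}(\sing_LT)=0$.
\end{theorem}

\begin{theorem}\label{t:dim}
$\sing\supp T$ has Hausdorff dimension at most $n-1$.
\end{theorem}

The Euclidean distance to the boundary of a spherical shell shows that Theorem~\ref{t:dim} is optimal.

As explained in \cite{ACS2}, the result of that paper is the version for hypersurfaces of the \emph{minimizing Sard conjecture} (\cite[Conjecture~1]{RT}, \cite[Problem~III]{Ag2}). The conjecture itself says that the points joined to a given point by a singular minimizer form a null set. Here a trajectory is singular if the differential of the end-point map at its control is not onto. This set is nowhere dense \cite{Ag1}, and it is null for distributions of corank two and for generic distributions \cite{R}. Lerario, Rizzi and Tiberio \cite{LRT} recently disproved the Sard conjecture for arbitrary singular curves (see also \cite{WZ}), but the minimizing conjecture holds in their example. We show that it is false in general. In particular, the theorem of \cite{ACS2} does not extend to targets of arbitrary codimension.

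\begin{theorem}\label{t:sard}
For some $n$ there are pointwise linearly independent $C^\infty$ vector fields on $\R^n$, which satisfy H\"ormander's condition and define a complete distance, and a compact set $K\subset\R^n$ of positive Lebesgue measure, such that every $x\in K$ is joined to the origin by a singular minimizer. Moreover, the distance $T$ to the origin satisfies
\begin{equation}\label{e:cusp}
\liminf_{x'\to x}\frac{T(x')-T(x)}{|x'-x|^{1/4}}<0\qquad(x\in K).
\end{equation}
Thus $T$ is differentiable at no point of $K$.
\end{theorem}

The dimension of the example is very large. We do not settle the conjecture for analytic or for equiregular structures.

Theorem~\ref{t:lip} combines Minty's parametrization of monotone sets with a needle variation like the one behind the Goh condition. In Theorem~\ref{t:sard}, the use of infinitely many discrete choices to fill a set of positive measure goes back to Kupka \cite{K}, and was brought to end-point maps in \cite{LRT}. To make all these choices minimizing we need a quantitative relative of Nikodym's set \cite{Ni}, obtained by a device familiar from hat-guessing games, and a Cantor set of jets in the spirit of Alberti \cite{Al} and Balogh \cite{B}.

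\section{Proofs}

\subsection{Smooth boundaries}
Cut off the fields outside a neighbourhood of $\overline\Omega$, and write $\Omega=\{\phi<0\}$ with $\nabla\phi\ne0$ on $\Gamma=\{\phi=0\}$. For $u\in L^2(0,1;\R^N)$ let $y$ solve $y'=\sum u_jX_j(y)$, $y(0)=x$, and set $\Phi(x,u)=\phi(y(1))$. The function $\Phi$ is $C^\infty$. If $p(\cdot)$ is the adjoint arc with $p(1)=\nabla\phi(y(1))$, then
\[
D_x\Phi=p(0),\qquad D_u\Phi=\big(\langle p(\cdot),X_j(y(\cdot))\rangle\big)_{j}.
\]
Since $T$ is the minimum time function with target $\Gamma$, for $x\in\Omega$ we have
\begin{equation}\label{e:basic}
T(x)=\min\{\|u\|:\Phi(x,u)=0\},\qquad \Phi(x,u)\le0\ \text{ if }\|u\|\le T(x).
\end{equation}
Call $(x,u)$ \emph{optimal} if $u$ attains this minimum. Optimal pairs with $x$ in a compact subset of $\Omega$ form a strongly compact set, by weak compactness and convergence of the norms. An optimal pair is \emph{singular} if $D_u\Phi(x,u)=0$. By \cite[Theorem~3.2]{ACS1}, $x\in\sing_LT$ if and only if there is a singular pair $(x,u)$.

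To a singular pair we attach $\nu=D_x\Phi/|D_x\Phi|$ and $z=(x,T(x),\nu)\in\R^{2n+1}$. The vector $\nu$ annihilates all $X_j(x)$. Taking a shortest bracket that it does not annihilate, we find $X\in\{X_1,\dots,X_N\}$ and an iterated bracket $Y$ such that
\begin{equation}\label{e:XY}
\langle\nu,X(x)\rangle=\langle\nu,Y(x)\rangle=0\ne\langle\nu,[X,Y](x)\rangle .
\end{equation}
This forces $n\ge2$. Fix one of the countably many choices of $(X,Y)$, and let $\mathcal S$ be the set of singular pairs satisfying \eqref{e:XY}.

\begin{lemma}\label{l:cone}
Each $(x_0,u_0)\in\mathcal S$ has a neighbourhood $\mathcal O$ in $\mathcal S$ such that $z(\mathcal O)$ is bi-Lipschitz to a subset of $\R^{n-1}$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the cone of all limits $(\xi,\theta,q)=\lim(z_i'-z_i)/\epsilon_i$, where $\epsilon_i\downarrow0$ and $z_i,z_i'$ come from pairs $(x_i,u_i),(x_i',u_i')\in\mathcal S$ tending to $(x_0,u_0)$. By compactness of the unit sphere, it suffices to find a linear map into $\R^{n-1}$ whose kernel meets $\mathcal C$ only at $0$.

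Let $Q$ be the quadratic form $D^2\Phi/|D_x\Phi|$ at $(x_0,u_0)$. Take $(\xi,\theta,q)\in\mathcal C$ and any $v$ with $\langle u_0,v\rangle=\theta\|u_0\|$. Then $\|u_i+\epsilon_iv\|=T(x_i')+o(\epsilon_i)$, so some control $u_i+\epsilon_iv+o(\epsilon_i)$ has norm $T(x_i')$. From \eqref{e:basic} and $D_u\Phi(x_i,u_i)=0$ we get
\[
\langle\nu_i,x_i'-x_i\rangle+\tfrac12\epsilon_i^2Q(\xi,v)\le o(\epsilon_i^2).
\]
The same holds with the two pairs exchanged and $(\xi,v)$ replaced by $(-\xi,-v)$. Hence $\xi\perp\nu_0$ and, adding the two inequalities,
\begin{equation}\label{e:mono}
\langle q,\xi\rangle\ge Q(\xi,v)\quad\text{whenever }\langle u_0,v\rangle=\theta\|u_0\|.
\end{equation}
From $|\nu|=1$ and \eqref{e:XY} we also obtain $q\perp\nu_0$ and
\begin{equation}\label{e:lin}
\langle q,W(x_0)\rangle+\langle\nu_0,DW(x_0)\xi\rangle=0\qquad(W\in\R X+\R Y).
\end{equation}
If the left side vanishes for all $\xi,q\perp\nu_0$, then $W(x_0)=0$ and $\nu_0$ annihilates $[X,W](x_0)$ and $[Y,W](x_0)$, so $W=0$. Thus \eqref{e:lin} and $\xi,q\perp\nu_0$ define a space $\mathcal V\supset\mathcal C$ of dimension $2n-3$. It remains to find an $(n-2)$-dimensional subspace of $\mathcal V$ meeting $\mathcal C$ only at $0$. Let $F$ be the span of $X(x_0)$ and $Y(x_0)$. It is nonzero by \eqref{e:XY}.

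Suppose $\dim F=1$, and take $W\ne0$ with $W(x_0)=0$. By \eqref{e:XY}, the space $E=\{\xi\perp\nu_0:\langle\nu_0,DW(x_0)\xi\rangle=0\}$ is a complement of $F$ in $\nu_0^\perp$. For $\xi\in E$, \eqref{e:lin} prescribes the linear form $q$ only on $F$. We may therefore choose $q=q(\xi)$ linearly so that $(\xi,0,q)\in\mathcal V$ and $\langle q,\xi\rangle=-\kappa|\xi|^2$. For large $\kappa$ this violates \eqref{e:mono} with $v=0$, unless $\xi=0$.

Suppose $\dim F=2$, and let $X=X_j$. Put $v_\epsilon=-\epsilon^{-1}\mathbf 1_{[0,\epsilon]}e_j$ and regard $A=X+\partial_{v_\epsilon}$ as a vector field on $\R^n\times L^2$. Rescaling time on $[0,\epsilon]$ shows that, as $\epsilon\to0$,
\[
\Phi(e^{\sigma X}x,u_0+\sigma v_\epsilon)\to\Phi(x,u_0)\quad\text{in }C^2_{loc}\text{ with respect to }(\sigma,x).
\]
So $A^2\Phi$ and $YA\Phi$ tend to $0$ at $(x_0,u_0)$, and $(bA+Y)^2\Phi\to b[X,Y]\Phi+Y^2\Phi$ there. The limit is positive for a suitable $b\in\R$. We have thus found $W=bX+Y$ and $v_*$ with $(W+\partial_{v_*})^2\Phi(x_0,u_0)>0$.

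Put $\xi_*=W(x_0)$ and $\theta_*=\langle u_0,v_*\rangle/\|u_0\|$, and let $q_0(\xi)\in F$ solve \eqref{e:lin}. The last inequality says that $\langle q_0(\xi_*),\xi_*\rangle<Q(\xi_*,v_*)$. On the $(n-2)$-dimensional space of vectors
\[
(\xi,\theta,q)=\big(a\xi_*+e,\ a\theta_*,\ q_0(a\xi_*+e)-\kappa e\big),\qquad a\in\R,\ e\in\nu_0^\perp\cap F^\perp,
\]
we have $\langle q,\xi\rangle-Q(\xi,av_*)\le-ca^2+C|a||e|+(C-\kappa)|e|^2$ with $c>0$. For large $\kappa$ this is negative definite, and \eqref{e:mono} fails again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lip}]
As $\mathcal S$ is separable, Lemma~\ref{l:cone} gives the first assertion. Shrink $\mathcal O$ so that \eqref{e:XY} holds on the compact set $\mathcal Z=\overline{z(\mathcal O)}$. Using \eqref{e:basic} at $x'$ with the control $T(x')u/T(x)$, and exchanging the two points, we get
\[
|\langle\nu,x'-x\rangle|\le C|z'-z|^2\qquad(z,z'\in\mathcal Z).
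\]
Suppose that the projection of $\mathcal Z$ to the $x$-space has positive $\mathcal H^{n-1}$ measure. By the area formula and \cite[3.2.2]{F}, it contains a compact set of positive measure on which $z$ is a Lipschitz function of $x$. By Whitney's extension theorem \cite[Chapter~VI]{St}, this set lies in a $C^{1,1}$ hypersurface with normal $\nu$. A $C^{1,1}$ function agrees with a $C^2$ function off a set of small measure \cite[3.1.15]{F}. So a subset of positive measure lies in a $C^2$ hypersurface $\{\psi=0\}$, with $\nabla\psi\neq0$ parallel to $\nu$.

The $C^1$ functions $X\psi$ and $Y\psi$ vanish on this subset. At a density point their tangential derivatives vanish too. Since $X$ and $Y$ are tangent there, $[X,Y]\psi=0$, contrary to \eqref{e:XY}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dim}]
For $(\xi,\lambda)\in\Gamma\times\R$, let $(y,p)$ solve the Hamiltonian system of $\frac12\sum\langle p,X_j(y)\rangle^2$ with $y(1)=\xi$ and $p(1)=\lambda\nabla\phi(\xi)$. Set $\mathcal E(\xi,\lambda)=y(0)$. The critical values of this smooth map between $n$-manifolds form a set of dimension at most $n-1$ \cite[3.4.3]{F}.

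Let $x\in\Omega$ be neither a critical value nor a point of the closed set $\sing_LT$. Each optimal pair $(x',u)$ with $x'$ near $x$ satisfies $u=\lambda D_u\Phi$. So it comes from a point of $\mathcal E^{-1}(x')$, which depends continuously on the pair. By compactness and the inverse function theorem, there are finitely many optimal pairs at $x$, and $T=\min_iT_i$ near $x$, where the smooth function $T_i$ is the norm of the control along the $i$-th local inverse of $\mathcal E$. Differentiating $\Phi=0$ gives $T(x)\nabla T_i(x)=-p_i(0)$, so these gradients are distinct. Near $x$, therefore, $\sing\supp T$ lies in the finitely many hypersurfaces $\{T_i=T_{i'}\}$. Theorem~\ref{t:lip} completes the proof.
\end{proof}

\subsection{A set of Nikodym type}
The plan for Theorem~\ref{t:sard} is as follows. A trajectory will choose infinitely many digits, which determine its end-point and a reward. A competitor that saves length by blurring the digits is displaced along a line depending on its digits. To reach the same end-point it must then use other digits, and these carry a smaller reward. The next lemma provides the lines and the rewards.

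Fix $d=2^{102}$. Let $\HH=\R\times\R^d\times\R^d$ be the Heisenberg group, with product
\[
(\tau,y,h)(\tau',y',h')=(\tau+\tau',\ y+y'+\tau'h,\ h+h').
\]
The first two components of this formula define a volume preserving action of $\HH$ on $\R^{1+d}$. From now on, constants may depend on $d$.

\begin{lemma}\label{l:nik}
There is an integer $k\ge200$ with the following property. For a large integer $J$, put $B=(0,2^{-100J})\times(0,2^{-kJ})^d$ and $B^\infty=\R\times(0,2^{-kJ})^d$. Then there are a finite set $\mathcal N_J\subset\HH$ and a function $R:\mathcal N_J\to\{0,\dots,2^{5J}\}$ such that:
\begin{itemize}
\item[a)] $aB\subset[J^{-1/2},1-J^{-1/2}]^{1+d}$ and $|h|_\infty\le2^{-200J}$ for $a=(\tau,y,h)\in\mathcal N_J$;
\item[b)] $\#\mathcal N_J\,|B|\ge1-CJ^{-1/2}$;
\item[c)] if $a\ne a'$ and $aB$ meets $a'B^\infty$, then $R(a)>R(a')$.
\end{itemize}
\end{lemma}

Note that the boxes $aB$ are disjoint, by c).

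\begin{proof}
\emph{Step 1: a procedure.} Let $M=\lceil\sqrt J\,\rceil\ge d$. Fix a partition of $(0,1)$, up to a countable set, into open intervals $I$ with $|I|\le\dist(I,\{0,1\})/(4d)$ and $\sum|I|^{1/2}<\infty$. We call its affine copies Whitney partitions.

For almost every $x=(\tau,y)\in(0,1)^{1+d}$ we define numbers $\theta_i$ and affine maps $\zeta^i:\R^{1+d}\to\R^d$ with $\zeta^i(x)\in(0,1)^d$. We start with $\zeta^0=y$ and $\theta_0=M^2/(4M-4)\ge1$. At step $i$, let $W$ be the open interval centred at $1/2$ of length $1/d$ if fewer than $J$ successes have occurred, and of length $1/M$ otherwise. The step is a \emph{success} if exactly one coordinate of $\zeta^i(x)$ lies in $W$. That coordinate is the \emph{winner}.

If $l$ is the winner, put $b^i_l=1/(4\theta_i)$, and let $I^i_l$ be the interval of the grid $\frac{|W|}{4d}\Z$ containing $\zeta_l^i(x)-b_l^i\tau$. For every other $l$, put $b_l^i=0$, and let $I_l^i$ be the interval containing $\zeta^i_l(x)$ in the Whitney partition of its component of $(0,1)\setminus\partial W$. Set
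\[
\zeta_l^{i+1}=(\zeta^i_l-b_l^i\tau-\inf I^i_l)/|I^i_l| .
\]
Put $\theta_{i+1}=4\theta_i/d=2^{-100}\theta_i$ after a success and $\theta_{i+1}=\theta_i$ after a failure. Stop after $J+1$ successes, and let $i_*$ be the number of steps.

The points with the same outcomes, winners and intervals form a \emph{cell}, which is open and convex. For a cell with $i_*\le5J$, write $0$ for each success and $1$ for each failure, and append zeros to get $5J$ digits. The integer with this binary expansion is the \emph{rank} of the cell.

\emph{Step 2: lines.} Given a cell $P$, let $h$ be such that $\zeta^{i_*}$ is constant in the direction $(1,h)$. The derivatives $V_l^i$ of $\zeta_l^i$ in this direction satisfy $V^i_l=b_l^i+|I^i_l|V_l^{i+1}$ and $V_l^{i_*}=0$. Since $\theta_{i+1}\ge\theta_i/d$, backward induction gives
\[
b_l^i\le V_l^i\le\frac1{2\theta_i},\qquad \theta_i(V_l^i-b_l^i)\le\frac d2|I_l^i|\le\frac18 .
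\]
Let $x\in P$ and $x'=x+s(1,h)$. If $|s|\le\theta_i$, the winner of step $i$ moves by at most $3/8$ and stays in $(0,1)$, while every other coordinate of $\zeta^i$ stays in its component of $(0,1)\setminus\partial W$. Also, if one of the first $J$ winners, say that of step $i$, is still in $W$ at $x'$, then $|s|\le4\theta_i/d=\theta_{i+1}$.

Suppose $x'\in(0,1)\times\R^d$, so that $|s|\le\theta_0$ and $x'\in(0,1)^{1+d}$. If all winners are still in their intervals $W$, induction gives $x'\in P$. Otherwise let $i$ be the first step whose winner has left $W$. Then the procedures at $x$ and $x'$ agree before step $i$, and step $i$ fails at $x'$. Hence \emph{any other cell with $i_*\le5J$ met by the line has greater rank than $P$}, when the latter is defined.

\emph{Step 3: most points are typical.} Fix $\tau$ and take $y$ uniformly at random. Given the outcomes and the lengths $|I_l^{i'}|$ of the earlier steps, $\zeta^i(x)$ is uniform on $(0,1)^d$. This follows by induction, because $|W|$ is a multiple of the grid size. So a step succeeds with conditional probability at least $1/3$ if $|W|=1/d$, and at least $1/M$ if $|W|=1/M$. The conditional expectation of $\prod_l|I^i_l|^{-1/2}$ is bounded independently of $J$. By the inequalities of Chebyshev and Markov, outside a set of measure $C/M$ we have
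\begin{equation}\label{e:typ}
i_*\le5J,\qquad \prod_{i,l}|I_l^i|\ge2^{-C_1J}.
\end{equation}
Keep only the cells satisfying \eqref{e:typ}. There are at most $2^{C_2J}$ of them. Indeed, if $\tau$ is confined to an interval of length $2^{-100J}$, the sum of $\prod_l|I_l^i|$ over all possible results of one step is at most $d+1$.

The \emph{chord} through $x\in P$ is the segment of the line $x+\R(1,h)$ on which the last winner is in $W$. Its projection on the $\tau$-axis has length
\[
\ell=4\theta_02^{-100J}/M=2^{-100J}M/(M-1).
\]
By Step 2 the chord lies in $P$, unless $\tau$ is within $\ell$ of $\{0,1\}$, or the winner of an earlier step $i$ is within $\ell/\theta_i$ of $\partial W$. Each winner is uniform on $W$. Summing a geometric series, these exceptions have measure at most $C/M$.

\emph{Step 4: boxes.} Let $D_P\subset(0,1)^d$ be the convex set of those $y_0$ for which the chord of the line $y=y_0+\tau h$ lies in $P$. We have shown that $\ell\sum_P|D_P|\ge1-C/M$. Put $\lambda=2^{-(k-200)J}$. The open cubes of the grid $\lambda\Z^d$ contained in $D_P$ cover it up to measure $C\lambda$. Over such a cube the initial time of the chord varies by at most $2^{C_1J}\lambda$, which is less than $\ell-2^{-100J}$ for large $k$. So we can choose one box $a((0,2^{-100J})\times(0,\lambda)^d)\subset P$ over each cube, where $a\in\HH$ has third component $h$. Let $R(a)$ be the rank of $P$.

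For large $k$ these boxes have total measure at least $1-C/M$. They satisfy c), with $\lambda$ in place of $2^{-kJ}$, by Step 2 and because boxes in the same cell lie over disjoint cubes. Now compress the $y$ variables by $2^{-200J}$ and fill the unit cube with translated copies. Property c) persists, since the lines stay in their own copy for $0<\tau<1$. Finally, discard the boxes that violate a).
\end{proof}

\subsection{A Cantor set of jets}
We need two copies of $\HH$, and write the points of $\HH^2$ as $(\tau,y,h)\in\R^2\times\R^{2d}\times\R^{2d}$. To obtain H\"ormander's condition without losing Lemma~\ref{l:nik}, we pass to polynomials. Let $\GG$ be the Lie group of pairs $(r,g)$, where $r\in\R$ and $g=(\tau,y,h):\R\to\HH^2$ is polynomial with $\deg\tau,\deg h\le k$ and $\deg y\le2k$. The product is
\[
(r,g)(r',g')=\big(r+r',\ g(\cdot)\,g'(\cdot-r)\big).
\]
We regard $\HH^2$ as the subgroup where $r=0$ and $g$ is constant. The coordinates on $\GG$ are $r$ and the coefficients $[g]_i$ of $z^i$ in $g(z)$. The map $\pr$ forgets the coordinates $h(0)$. Left multiplications induce unipotent affine maps of $\pr\GG$, which preserve Lebesgue measure.

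Put $\kappa_i=\max(k+1-i,1)$, $\eps_1=1$ and $\eps_{j+1}=2^{-j^4}\eps_j$. Thus $\eps_{j+1}=\eps_j^{1+o(1)}$. We only use indices $j\ge j_0$, where $j_0$ is large, and all constants are independent of $j_0$. Set
\[
D_j^\kappa=\eps_{j+1}^\kappa\Z\cap\eps_j^\kappa[j^{-2},1-j^{-2}],\qquad I_j=[\tfrac12j^{-2},1-\tfrac12j^{-2}].
\]
The alphabet $\mathcal A_j\subset\GG$ consists of the $(r,g)$ such that $r\in D_j^1$, the coefficients of degree $i\ge1$ lie in $D_j^{\kappa_i}$, and both components of $g(0)\in\HH^2$ are images of points of $\mathcal N_{j^4}$ under the automorphism
\[
(\tau,y,h)\mapsto(\eps_j^{100}\tau,\ \eps_j^ky,\ \eps_j^{k-100}h).
\]
For $a\in\mathcal A_j$, let $R(a)$ be the sum of the values of $R$ at these two points. The box $\mathcal B_j\subset\GG$ consists of the $(r,g)$ such that $r\in\eps_jI_j$, the coefficients of degree $i\ge1$ lie in $\eps_j^{\kappa_i}I_j$, and
\[
\tau(0)\in\eps_j^{100}I_j^2,\qquad y(0)\in\eps_j^kI_j^{2d},\qquad|h(0)|_\infty\le2^{1-200j^4}\eps_j^{k-100}.
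\]
For a word $\omega=(a_j)\in\prod_{j\ge j_0}\mathcal A_j$ define
\[
\bg(\omega)=a_{j_0}a_{j_0+1}\cdots,\qquad G(\omega)=\sum_j\eps_{j+1}^6R(a_j).
\]
The product converges because $a_j=O(\eps_j)$.

\begin{lemma}\label{l:cantor}
\textup{a)} The points $\pr\bg(\omega)$ form a compact set of positive measure.

\textup{b)} Let $0\le\delta\le1$, $s\in\R^2$ and $\bar h\in\R^{2d}$. Suppose that $\bg(\omega)=\bg(\omega')(\tilde r,\tilde g)$, where $|\tilde r|\le\delta$ and $|[\tilde g-(s,0,\bar h)]_i|\le\delta^{\kappa_i}$ for all $i\ge0$. Then
\[
G(\omega)-G(\omega')\ge(|s|+|\bar h|)^{1/10}-C\delta^4 .
\]
\end{lemma}

\begin{proof}
We use two elementary facts. First, bounds $[f]_i=O(\gamma\eps_j^{\kappa_i})$ for all $i\ge i_0$ survive a translation of the variable by $O(\eps_j)$. Second, let two polynomials of degree at most $k$ have constant terms $O(\eps_j)$ and other coefficients $O(\eps_j^{\kappa_i})$. Then their product has coefficients $O(\eps_j^{\kappa_i+1})$ for $i\ge1$.

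Consequently, if $a=(r_a,g_a)\in\mathcal A_j$ and $b=(r_b,g_b)\in\mathcal B_{j+1}$, then $(r,g)=ab$ satisfies
\begin{equation}\label{e:prod}
\begin{gathered}
r=r_a+r_b,\qquad g(0)=g_a(0)g_b(0)+O(\eps_j^{k+1}),\\
[g]_i=[g_a]_i+[g_b(\cdot-r_a)]_i+O(\eps_j^{\kappa_i+1})\qquad(i\ge1).
\end{gathered}
\end{equation}
Here $[g_b(\cdot-r_a)]_i=O(2^{-j^4}\eps_j^{\kappa_i})$. Together with Lemma~\ref{l:nik}\,a), this gives $a\mathcal B_{j+1}\subset\mathcal B_j$.

\emph{Claim.} Let $(r,g)=ab$ and $(r',g')=a'b'$ be two such products. Suppose that, for some $s$ and $\bar h$ and with given implied constants,
\begin{equation}\label{e:close}
\begin{gathered}
r-r'=O(\eps_j^{3/2}),\qquad[g-g']_i=O(\eps_j^{\kappa_i+1/2})\quad(i\ge1),\\
g(0)=g'(0)(s,0,\bar h)+O(\eps_j^{k+1}).
\end{gathered}
\end{equation}
If $j$ is large, then $a=a'$ or $R(a)>R(a')$.

Indeed, $r_a\ne r_{a'}$ would give $|r-r'|\ge(j+1)^{-2}\eps_{j+1}$, so $r_a=r_{a'}$. By \eqref{e:prod}, the polynomial $(g_a-g_{a'})(\cdot+r_a)+g_b-g_{b'}$ has coefficients $O(\eps_j^{\kappa_i+1/2})$ for $i\ge1$. If $g_a-g_{a'}$ had degree $i\ge1$, the $i$-th one would have size at least $(j+1)^{-2}\eps_{j+1}^{\kappa_i}$. So $g_a-g_{a'}$ is constant.

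Next, $s=O(\eps_j^{100})$ by \eqref{e:close}. Work in one of the two copies of $\HH$, and write $g_b(0)=(\tau_b,y_b,h_b)$. The point $g_a(0)(\tau_b,y_b)$ is the image under $g_{a'}(0)$ of a point with $y$ component
\[
y_{b'}+sh_{b'}+O(\eps_j^{k+1})=y_{b'}+O(2^{-100j^4}\eps_{j+1}^k)\in(0,\eps_{j+1}^k)^d.
\]
Lemma~\ref{l:nik}\,c), applied in both copies, proves the Claim.

a) Use the Claim with $s=0$, and again with $a$ and $a'$ exchanged. It shows that the sets $\pr(a\mathcal B_{j+1})$, $a\in\mathcal A_j$, are disjoint. For a fixed exponent $Q$ we have
\[
|\pr\mathcal B_j|=(1-O(j^{-2}))\eps_j^Q,\qquad\#\mathcal A_j=(1+O(j^{-2}))(\eps_j/\eps_{j+1})^Q,
\]
by Lemma~\ref{l:nik}\,b). So the decreasing compact sets $\bigcup\pr(a_{j_0}\cdots a_j\mathcal B_{j+1})$ have measure bounded away from zero. Their intersection is the set in question.

b) Put $S=|s|+|\bar h|$. If $\omega=\omega'$, then $S\le C\delta^{k+1}$ and we are done. Otherwise let $j$ be the first index with $a_j\ne a'_j$. Cancelling the common factors gives $(r,g)=(r',g')(\tilde r,\tilde g)$, with $(r,g)\in a_j\mathcal B_{j+1}$ and $(r',g')\in a'_j\mathcal B_{j+1}$. Evaluating the polynomials at $r'$, and using the definition of $G$, we find
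\[
S\le C(\eps_j^{100}+\delta^{k+1}),\qquad|G(\omega)-G(\omega')|\le\eps_j^6 .
\]
This proves b) if $\delta\ge\eps_j^{3/2}$. If $\delta<\eps_j^{3/2}$, the two facts above show that \eqref{e:close} holds. Then $R(a_j)>R(a_j')$, and
\[
G(\omega)-G(\omega')\ge\eps_{j+1}^6-\sum_{i>j}2^{1+5i^4}\eps_{i+1}^6\ge\tfrac12\eps_{j+1}^6\ge S^{1/10}.\qedhere
\]
\end{proof}

\subsection{The vector fields}
Let $m=2d+4$ and $\widehat\GG=\GG\times\R_w\times\R^m_\alpha$. Our space is
\[
\R^n=\R_t\times\R_v\times\R_\varrho\times\widehat\GG .
\]
The variable $v$ will select the letters, $w$ will store the reward, and $\alpha$ serves to make the rank constant. List the elements
\[
(a,\eps_{j+1}^6R(a),\alpha)\in\widehat\GG,\qquad a\in\mathcal A_j,\ \alpha\in(D_j^1)^m,
\]
as $\hat a_{j,1},\dots,\hat a_{j,n_j}$, and let $\hat a_{j,0}$ be the identity. We have $n_j\le2^{Cj^4}$. For a large constant $C_0$ put
\[
\ell_j=2^{-C_0j^4},\qquad\mu_j=2^{-j^{13/3}},\qquad\sigma_j=2^{-j^{14/3}}.
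\]
In the list $\ell_j,\mu_j,\sigma_j,\eps_j$, each sequence decays faster than every power of the preceding one.

\emph{Stage $j$} consists of the indices $\iota=(j,i)$ with $1\le i\le n_j+1$. In the $t$-interval $(2^{-j},2^{1-j})$ place intervals $P_{j,1},Q_{j,1},P_{j,2},Q_{j,2},\dots$ from left to right. They have length $\ell_j$, and are at distance more than $\ell_j$ from each other and from the end-points. Let $\iota^-$ be the index immediately to the left of $\iota$, so that $(j,1)^-=(j+1,n_{j+1}+1)$. Whenever $\iota$ and $j$ occur together, $j$ is the stage of $\iota$.

Fix $\chi\in C_c^\infty(0,1)$, nonnegative, symmetric about $1/2$ and of integral one. Let $\chi_\iota$ be its rescaling to $Q_\iota$ with integral one. Put $c(t)=\mu_j\chi'((t-\inf P_\iota)/\ell_j)$ on $P_\iota$, and $c=0$ elsewhere. Fix a $C^\infty$ function $\psi$ equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[3/4,\infty)$. Set
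\[
V_{j,1}=\{\sigma_j\},\qquad V_{j,n_j+1}=\{0\},\qquad V_{j,i}=\{0,\sigma_j\}\ \text{ otherwise},
\]
and
\[
f_\iota(v)=(v-\min V_\iota)^2(v-\max V_\iota)^2\ge\dist(v,V_\iota)^4 .
\]
For $i\le n_j$, let $Y_{j,i}$ be the \emph{right}-invariant field on $\widehat\GG$, of size $O(\eps_j)$, whose time one flow is left multiplication by $\hat a_{j,i}\hat a_{j,i-1}^{-1}$. Put $Y_{j,n_j+1}=0$. Let $Z_1,Z_2$ and $H_4,\dots,H_{m-1}$ be the \emph{left}-invariant fields on $\GG$ that agree at the identity with the coordinate fields of $\tau(0)$ and of $h(0)$, respectively.

Let $\beta(t)=e^{-1/t}$ for $t>0$ and $\beta(t)=0$ otherwise. Put $\beta_1=\beta_2=\beta(t-2)$, $\beta_3=\beta(t-4)$, and $\beta_i=\beta(t-6)$ for $4\le i<m$. Define
\begin{align*}
X_0&=\partial_t+\sum_\iota\chi_\iota(t)\big(\mu_jf_\iota(v)Z_1+\psi(v/\sigma_j)Y_\iota\big),\\
X_1&=\partial_{\alpha_1}+\big(c(t)+\beta(3-t)\varrho^{20}+\beta_1\big)\partial_v,\\
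X_2&=\partial_{\alpha_2}+\big(\beta(3-t)\varrho^{20}+\beta_2\big)\partial_w,\\
X_3&=\partial_{\alpha_3}+\beta_3\partial_\varrho,\\
X_i&=\partial_{\alpha_i}+\beta_iH_i\qquad(4\le i<m),\\
X_m&=\partial_{\alpha_m}+\beta(5-t)(\partial_\varrho+Z_2).
\end{align*}
The remaining fields $X_i$, $i>m$, are the left-invariant fields on $\GG$ corresponding to the coordinates $r$, $[\tau]_k$, $[h]_k$ and $[y]_{2k}$.

By the decay of $\mu_j$ and $\eps_j$, all these fields are $C^\infty$. They are pointwise independent, as one sees from the $\partial_t$ and $\partial_\alpha$ components.

We check H\"ormander's condition. The fields with $i>m$ generate the Lie algebra of $\GG$, since bracketing with $\partial_r$ differentiates polynomials. Modulo the directions of $\GG$, one of $[X_0,X_3]$ and $[X_0,X_m]$ is a nonvanishing multiple of $\partial_\varrho$ near any given point. For $t<3$, twenty brackets of $\partial_\varrho$ with $X_1$ or $X_2$ give $\partial_v$ and $\partial_w$. For $t\ge3$ these directions are given by $[X_0,X_1]$ and $[X_0,X_2]$. The fields themselves then give $\partial_\alpha$ and $\partial_t$.

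Along any trajectory from the origin, the $\widehat\GG$ component factors as $AB$. Here $A$ and $B$ start at the identity, $A$ is driven by the terms containing the $Y_\iota$, and $B$ by all other terms, which are left-invariant. If the length is bounded, then so are $t$ and $\varrho$, hence $v$, and hence $A$ and $B$. So the distance is complete.

\subsection{The minimizers}
Let $\lambda_j>0$ solve $\int_{P_\iota}\lambda_jc^2(1-\lambda_j^2c^2)^{-1/2}dt=\sigma_j$, and put
\[
\Lambda_j=\lambda_j\sigma_j-\int_{P_\iota}\Big(1-\sqrt{1-\lambda_j^2c^2}\Big)dt .
\]
These numbers depend only on the stage. We have $\lambda_j\sim\sigma_j/\int_{P_\iota}c^2=\sigma_j^{1+o(1)}$ and $\Lambda_j\sim\lambda_j\sigma_j/2$, so $\Lambda_j\ge\sigma_j^2$.

We shall fix a small $\eta>0$, and then take $j_0$ large in terms of $\eta$. Let
\[
\Pi=\{\pi\in\R^{m-1}:|\pi|\le\eta,\ \pi_2\ge\eta/2\}.
\]
A \emph{pattern} is a choice of $\bar v_\iota\in V_\iota$ for all $\iota$. It \emph{jumps} at $\iota$ if $\bar v_\iota\ne\bar v_{\iota^-}$. Put $\lambda_\iota=\lambda_j(\bar v_\iota-\bar v_{\iota^-})/\sigma_j\in\{0,\pm\lambda_j\}$. A pattern and a point $\pi\in\Pi$ define a unit vector $p(t)$ by
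\[
p_1=\pi_1\beta_1+\sum_\iota\lambda_\iota c\,\mathbf 1_{P_\iota},\qquad p_i=\pi_i\beta_i\ \ (2\le i<m),\qquad p_i=0\ \ (i\ge m),
\]
and $p_0=(1-\sum_{i\ge1}p_i^2)^{1/2}\ge1/2$.

Consider any trajectory from the origin to $\{t=7\}$, with length $L$ and control $u$, $|u|=1$. Integrals without a differential are taken along it, with respect to arc length. Put $c_\iota=\int\mathbf 1_{P_\iota}(t)c(t)u_1$ and $\xi_i=\int\beta_iu_i$. Since $\dot t=u_0$ and $1=\langle p,u\rangle+\frac12|u-p|^2$,
\begin{equation}\label{e:cal}
L=\int_0^7p_0\,dt+\sum_\iota\lambda_\iota c_\iota+\langle\pi,\xi\rangle+\frac12\int|u-p(t)|^2 .
\end{equation}

A pattern has at least two jumps in stage $j$. It has exactly two when, for some $1\le i_j\le n_j$, we have $\bar v_{j,i}=\sigma_j$ for $i\le i_j$ and $\bar v_{j,i}=0$ for $i>i_j$. We then say that it \emph{selects} $\hat a_{j,i_j}$. In this case the time one flows of the fields $\psi(\bar v_\iota/\sigma_j)Y_\iota$ of the stage compose to left multiplication by $\hat a_{j,i_j}$.

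Take a pattern that selects an element in every stage, and hence a word $\omega$ and vectors $\alpha^j\in(D_j^1)^m$. For $\pi\in\Pi$, let $\gamma$ be the trajectory from the origin with $u=p(t)$, stopped at $t=7$. Along $\gamma$ we have $\varrho=0$ for $t\le4$, and $v=\bar v_\iota$ and $f_\iota(v)=0$ on $Q_\iota$. So its end-point $x$ is given by $t=7$ and
\begin{equation}\label{e:end}
\begin{gathered}
v=\xi_1^*,\qquad w=G(\omega)+\xi_2^*,\qquad\varrho=\xi_3^*,\\
(r,g)=\bg(\omega)\big(0,0,(\xi_i^*)_{i\ge4}\big),\qquad\alpha=\sum_j\alpha^j+\alpha^*,
\end{gathered}
\end{equation}
where $\xi_i^*=\int_2^7\pi_i\beta_i^2p_0^{-1}dt$. The vector $\alpha^*$ depends only on $\pi$, because $c$ is odd about the centre of each $P_\iota$. By \eqref{e:cal}, the length of $\gamma$ is
\begin{equation}\label{e:len}
L^*=2+2\sum_j\Lambda_j+\int_2^7p_0\,dt+\langle\pi,\xi^*\rangle .
\end{equation}

\begin{lemma}\label{l:min}
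If $\eta$ is small and $j_0$ is large, every such $\gamma$ is length minimizing.
\end{lemma}

\begin{proof}
Consider a unit speed trajectory from the origin to $x$ of length $L\le L^*$. Below, constants depend neither on $\eta$ nor on $j_0$. Put
\[
E=\int\Big(\max(-u_0,0)+\sum_{i\ge m}u_i^2\Big).
\]
Then $E\le\int|u-p|^2$ for each vector $p$ defined above, and also for $p=e_0=(1,0,\dots,0)$. Since $L^*=\int_0^7p_0^{-1}dt\le7+C\eta^2$,
\begin{equation}\label{e:small}
E\le\int|u-e_0|^2=2(L-7)\le C\eta^2 .
\end{equation}
The coordinate $t$ never falls more than $E$ below a value it has already taken. In particular, when $t\le3$ the term $\beta_3\partial_\varrho$ has not yet acted, and so $|\varrho|\le C\sqrt E$. Hence $\beta(3-t)\varrho^{20}=O(E^{10})$ along the whole trajectory. Put
\[
s_1=\sum_\iota\mu_j\int\chi_\iota(t)f_\iota(v)u_0,\qquad s_2=\int\beta(5-t)u_m,\qquad\bar h=(\xi_i-\xi^*_i)_{i\ge4},
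\]
and let $\Delta=|s_1|+E^{10}$ and $S=|s|+|\bar h|$.

\emph{Step 1: the pattern of the competitor.} Let $v_\iota$ be the sum of $c_{\iota'}$ over all $P_{\iota'}$ to the left of $Q_\iota$. Then $c_\iota=v_\iota-v_{\iota^-}$ and $|v_\iota|\le C\mu_{j_0}$. Moreover,
\begin{equation}\label{e:frozen}
v=v_\iota+O(E^{10})\quad\text{whenever }t\in Q_\iota .
\end{equation}
To see this, consider an interval $P_{\iota'}$ of stage $j'$. If $\ell_{j'}>E$, then at such a moment it has been left for good or has not yet been entered, according as it lies to the left or to the right of $Q_\iota$. On all the other intervals, $|c|\le C\ell_{j'}^{10}\le CE^{10}$.

Since $\int\chi_\iota(t)u_0=1$ and $\sum_\iota\mu_j\chi_\iota\le C$, \eqref{e:frozen} gives $s_1=\sum_\iota\mu_jf_\iota(v_\iota)+O(E^{10})$. From now on, $\bar v_\iota$ denotes a point of $V_\iota$ nearest to $v_\iota$. Then
\begin{equation}\label{e:dev}
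\mu_j|v_\iota-\bar v_\iota|^4\le C\Delta .
\end{equation}
For the rightmost index, $v_\iota=\int cu_1$ and $\bar v_\iota=0$. Using $|v_\iota|\le C\mu_{j_0}$ we obtain
\begin{equation}\label{e:last}
\Big|\int cu_1\Big|\le C\Delta^{1/5}.
\end{equation}

Let the pattern $\bar v$ have $2+q_j$ jumps in stage $j$, and put $F=\sum q_j\Lambda_j\ge0$. Apply \eqref{e:cal} with this pattern and the same $\pi$. By \eqref{e:dev}, replacing each $c_\iota$ by $\bar v_\iota-\bar v_{\iota^-}$ causes an error of at most
\[
C\Delta^{1/4}\sum_jn_j\lambda_j\mu_{j+1}^{-1/4}\le\eta\Delta^{1/4},
\]
if $j_0$ is large. Comparison with \eqref{e:len} yields
\begin{equation}\label{e:gap}
L-L^*\ge\tfrac12E+F-\eta\Delta^{1/4}+\langle\pi,\xi-\xi^*\rangle .
\end{equation}
Set $\delta=\sqrt E+\Delta+F$. By \eqref{e:small}, and since $|s_1|\le C\mu_{j_0}/\ell_{j_0}$ and $F\le\sum n_j\Lambda_j$, we have $\delta+S\le C\eta$ for large $j_0$.

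\emph{Step 2: the factor $A$.} Let $j_1$ be the first $j\ge j_0$ with $\sigma_j^5\le\delta$, or $j_1=\infty$ if $\delta=0$. Let $j_0\le j<j_1$. Then $F<\Lambda_j$, so $\bar v$ selects an element in stage $j$. By \eqref{e:frozen} and \eqref{e:dev}, on each $Q_\iota$ of this stage
\[
|v-\bar v_\iota|\le C(\sigma_j^5/\mu_j)^{1/4}\le\sigma_j/4,
\]
so that $\psi(v/\sigma_j)=\psi(\bar v_\iota/\sigma_j)$. As $E<\ell_j$, these intervals are traversed in order, and after those of all higher stages. Thus stage $j$ multiplies $A$ on the left by exactly the selected element.

The stages $j\ge j_1$ move $A$ by $O(\eps_{j_1}/\ell_{j_1})=O(\sigma_{j_1}^{5(k+1)})=O(\delta^{k+1})$. Complete the selected letters arbitrarily to a word $\omega'$. Then the $\GG$ and $w$ components of the final value of $A$ are $\bg(\omega')+O(\delta^{k+1})$ and $G(\omega')+O(\delta^{k+1})$.

\emph{Step 3: the factor $B$.} Let $(r,(\tau,y,h))$ be the $\GG$ component of $B$. Then $|r|\le C\delta$ at all times. For fixed $z\in[-1,1]$, in each copy of $\HH$,
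\[
\dot\tau=U+(z-r)^ku_\tau,\qquad\dot h=U'+(z-r)^ku_h,\qquad\dot y=\dot\tau\,h+(z-r)^{2k}u_y .
\]
Here $u_\tau,u_h,u_y$ are controls of index greater than $m$, so their $L^1$ norms are $O(\delta)$. The inputs $U$ and $U'$ are the coefficients of the fields $Z_i$ and $H_i$, and are bounded in $L^1$. Since $U$ acts only when $t<5$ and $U'$ only when $t>6$, the first has ceased before the second begins. Hence the final value is
\[
(\tau,y,h)(z)=\big(s,0,(\xi_i)_{i\ge4}\big)+O\big(\delta(\delta+|z|)^k\big).
\]
The error is a polynomial of degree at most $2k$. Its bounds on $[-\delta,\delta]$ and on $[-1,1]$ show that its $i$-th coefficient is $O(\delta^{\kappa_i})$.

\emph{Step 4: conclusion.} The competitor ends at the point \eqref{e:end}. By Steps 2 and 3, equality of the $\GG$ components gives the hypothesis of Lemma~\ref{l:cantor}\,b), with $C\delta$ in place of $\delta$. Equality of the $v$, $w$ and $\varrho$ components, together with \eqref{e:last}, then gives
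\begin{gather*}
|\xi_1-\xi_1^*|\le C\Delta^{1/5},\qquad\xi_3-\xi_3^*=-s_2,\\
\xi_2-\xi_2^*=G(\omega)-G(\omega')+O(\delta^{20})\ge S^{1/10}-C\delta^4 .
\end{gather*}
Insert these in \eqref{e:gap}. Since $\pi_2\ge\eta/2$, $|\pi|\le\eta$ and $\Delta^{1/5}\le S^{1/5}+E^2$,
\[
L-L^*\ge\tfrac12E+F+\tfrac\eta2S^{1/10}-C\eta\big(S^{1/5}+E^2+F^4\big).
\]
As $E,F,S\le C\eta$, the right side is nonnegative for small $\eta$. Hence $L=L^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sard}]
Let $K$ be the set of all end-points \eqref{e:end}. It is a continuous image of a compact set. The map $\pi\mapsto\xi^*$ is the gradient of $-\int_2^7p_0\,dt$, whose Hessian is positive definite, so $\xi^*(\Pi)$ has interior points. The sums $\sum\alpha^j$ fill a set of positive measure, by the count used in Lemma~\ref{l:cantor}\,a). Now apply Fubini's theorem to the three groups of variables
\[
\pr(r,g),\qquad(v,w,\varrho,h(0)),\qquad\alpha .
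\]
Lemma~\ref{l:cantor}\,a) and \eqref{e:end} show that $K$ has positive measure.

Let $x\in K$ be the end-point of $\gamma$. By Lemma~\ref{l:min}, $T(x)=L^*$. Vary the multipliers $\lambda_\iota$ for $\iota=(j_0,1)$ and $\iota=(j_0,2)$, smoothly in $\epsilon$, so that $v=\sigma_{j_0}-\epsilon$ on $Q_{j_0,1}$ and $v$ is unchanged on all other $Q_\iota$. For small $\epsilon$, the only effect on the end-point comes from the term $\mu_{j_0}f_{j_0,1}(v)Z_1=\mu_{j_0}\epsilon^4Z_1$. So the new end-point is $x_\epsilon=x+O(\epsilon^4)$.

The derivative of the length spent in $P_\iota$ with respect to the increment of $v$ is $\lambda_\iota$. The first increment decreases by $\epsilon$ and has multiplier $\lambda_{j_0}>0$. The second increases by $\epsilon$ and has multiplier $0$ or $-\lambda_{j_0}$. So the new length is at most $T(x)-\lambda_{j_0}\epsilon/2$ for small $\epsilon>0$, which proves \eqref{e:cusp}.

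Finally, parametrize these trajectories by $t\in[0,7]$. If the differential of the end-point map were onto at $\gamma$, the implicit function theorem would bring $x_\epsilon$ back to $x$ by a change of control of size $O(\epsilon^4)$. This would give a trajectory to $x$ shorter than $T(x)$. Hence $\gamma$ is singular.
\end{proof}

\end{document}
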